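\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage{mathrsfs}
\usepackage[citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{definition}[subsection]{Definition}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Reflection Orders, Torsion Classes And Braid Graph]{Reflection Orders, Torsion Classes And Braid Graph of Arbitrary Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Dyer's conjecture that the braid graphs of every Coxeter group are connected: on any finite set of positive roots, any two reflection orders are related by successive reversals of dihedral strings. The same holds between any two comparable biclosed sets, which extends Tits' theorem on reduced expressions to elements of ``infinite length''. For the roots of bounded depth in a group of finite rank $n$, we show further that the relations among the reversals are generated by commutations and by relations of rank three, and that the reversals and their higher rank analogues form a homotopy sphere of dimension $n-2$. The proofs rest on a description of all biclosed sets by torsion classes of a preprojective algebra.
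\end{abstract}

\maketitle

\section*{Introduction}

In a Coxeter system $(W,S)$, a reduced expression of an element can be recorded by the order in which it produces the inversions of that element. The theorem of Matsumoto and Tits \cite{Tits} says that any two of these orders are related by braid moves, each of which reverses the positive roots of a dihedral subgroup. When $W$ is finite, the reduced expressions of the longest element order all of the positive roots. When $W$ is infinite, their place is taken by the \emph{reflection orders}, which Dyer \cite{DyerHecke} introduced to study Hecke algebras and Bruhat intervals. The inversion sets are then replaced by the \emph{biclosed sets}, which behave like group elements of possibly infinite length.

Dyer conjectured that the basic theory of reduced expressions survives in this setting. Two of his conjectures \cite{DyerWeak} say that chains of biclosed sets come from reflection orders and that the biclosed sets form a lattice. A third, recorded in \cite{Wang}, is the counterpart of Tits' theorem. For a finite set $R$ of positive roots, the \emph{braid graph} has as vertices the restrictions to $R$ of the reflection orders, and two vertices are adjacent if they differ by the reversal of a dihedral substring. The conjecture is that this graph is always connected.

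Wang \cite{Wang} proved the lattice conjecture and the braid graph conjecture for the affine Weyl groups of rank three. His argument uses the fact that every biclosed set of these groups, or its complement, is the inversion set of a finite or infinite reduced word. The lattice conjecture was later proved for all affine groups by Barkley and Speyer \cite{BS}. Barkley, Defant, Hersh, McCammond, McConville and Speyer \cite{Six} proved the first two conjectures in rank three, by showing that biclosed sets of that rank are weakly separable by hyperplanes. For the braid graph conjecture we know of no result beyond \cite{Wang}.

In this paper we prove the braid graph conjecture for every Coxeter system, of finite or infinite rank (Theorem \ref{thm:main}). We prove it for the roots between any two biclosed sets $A\subset B$, so that Tits' theorem is the case where $A$ is empty and $B$ is finite. Moreover, we only need those edges which come from reversing an entire dihedral string in a reflection order of all positive roots. We then determine the higher structure when $S$ is finite and $R$ consists of all roots up to a given depth. The relations among braid moves are generated by commutations and by relations of rank three (Theorem \ref{thm:relations}). If strings of every rank are allowed, one obtains a homotopy sphere of dimension $|S|-2$ (Theorem \ref{thm:sphere}).

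The difficulty is that biclosed sets of higher rank need not be separable by hyperplanes, so one cannot move between reflection orders by moving linear functionals. We use torsion classes of a preprojective algebra instead. In Dynkin type they realize the weak order, by a theorem of Mizuno \cite{Mizuno}. In affine type they were related to biconvex sets by Baumann, Kamnitzer and Tingley \cite{BKT}. Dana, Speyer and Thomas \cite{DST} proposed a quotient of the lattice of torsion classes as an extension of the weak order in general, and Barkley \cite{Barkley} related that lattice to the biclosed sets in type $\widetilde A$. We show that all biclosed sets of any Coxeter group of finite rank arise from torsion classes. The first two conjectures, in finite rank, follow along the way. Our argument needs a finer statement, namely that the roots of depth at most $d$ in a join depend only on the roots of depth at most $d$ in its terms.

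In section \ref{sec:torsion}, we attach a set of roots to each torsion class of the preprojective algebra of a graph.

In section \ref{sec:biclosed}, we unfold an arbitrary root system to a graph and obtain the properties of biclosed sets that we need. We also show that the biclosed sets of a graph form a complete lattice quotient of its torsion classes.

In section \ref{sec:finite}, we truncate the biclosed sets to bounded depth and describe the faces of the resulting finite lattices by reflection subgroups.

In section \ref{sec:braid}, we prove the braid graph conjecture. Section \ref{sec:higher} treats the relations among braid moves and the homotopy sphere.

\section{Preliminaries}\label{sec:prelim}

Let $(W,S)$ be a Coxeter system. We assume that $S$ is finite, except where section \ref{sec:braid} says otherwise. Let $V$ be the real vector space with basis $\{\alpha_s\mid s\in S\}$. Give it a symmetric bilinear form with $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$ if $m_{st}$ is finite, and with $(\alpha_s,\alpha_t)$ an integer at most $-2$ otherwise. The choice $-2$ gives the standard root system. Write $\Phi$ and $\Phi^+$ for the roots and the positive roots, $s_\gamma$ for the reflection in $\gamma$, and $\Phi_w=\Phi^+\cap w(-\Phi^+)$ for $w\in W$. Disjoint union is written $\uplus$.

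The \emph{depth} of $\gamma\in\Phi^+$ is the least length of an element of $W$ that makes $\gamma$ negative. The roots of depth at most $d$ form a finite set $X_d$, and $X_1$ is the set of simple roots. For $\gamma\neq\alpha_s$ the depths of $\gamma$ and $s\gamma$ differ by at most one, and $s\gamma$ is deeper only if $(\gamma,\alpha_s)<0$. See \cite[Section 4.6]{BB}. Every nonsimple positive root has a \emph{descent}, that is, some $s\in S$ which lowers its depth.

We use the following facts from \cite{DyerSubgroup}. A reflection subgroup $W'$ is a Coxeter group, with positive roots $\Psi=\{\gamma\in\Phi^+\mid s_\gamma\in W'\}$ and a canonical set $\Delta\subset\Psi$ of simple roots. A set of positive roots is the canonical simple system of the subgroup generated by its reflections if each of its two element subsets has this property. If $w\in W'$, $\alpha\in\Delta$ and $ws_\alpha$ is longer than $w$ in $W'$, then
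$$\Phi_{ws_\alpha}\cap\Psi=(\Phi_w\cap\Psi)\uplus\{w\alpha\}.$$

A \emph{line} is the intersection of $\Phi^+$ with a plane spanned by two roots. The lines are the positive systems of the maximal dihedral reflection subgroups, and two lines share at most one root. The canonical simple roots $\mu,\nu$ of a line are its \emph{ends}. In angular order the line reads
$$\mu,\ s_\mu\nu,\ s_\mu s_\nu\mu,\ \dots,\ s_\nu s_\mu\nu,\ s_\nu\mu,\ \nu .$$
If $\beta,\gamma,\beta'$ are consecutive in this list, then $s_\gamma\beta=-\beta'$. An infinite line has the form $\beta_1,\beta_2,\dots,\beta_2',\beta_1'$, where $s_{\beta_k}\beta_l'=\beta_{2k+l-1}$ and $s_{\beta_k'}\beta_l=\beta'_{2k+l-1}$. A \emph{section} of a line is an initial or final section of this list.

A set of roots is \emph{closed} if it contains every root that is a nonnegative combination of two of its members. A set $B\subset\Phi^+$ is \emph{biclosed} if $B$ and $\Phi^+\setminus B$ are closed, or equivalently if $B$ meets each line in a section. The biclosed sets form a poset $\mathscr B(\Phi^+)$ under inclusion. A \emph{reflection order} is a total order on $\Phi^+$ which induces the angular order or its reverse on each line. Its initial sections are biclosed. By induction on depth in $W'$, a closed set which contains the simple roots of a reflection subgroup $W'$ contains all of its positive roots.

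For any $B\subset\Phi^+$ put $B^{\pm}=B\cup-(\Phi^+\setminus B)$, and define $w\cdot B\subset \Phi^+$ by $(w\cdot B)^\pm=w(B^\pm)$. This action of $W$ preserves $\mathscr B(\Phi^+)$ by \cite[Lemma 4.1]{DyerWeak}. For $s\in S$, the set $s\cdot B$ contains $\alpha_s$ exactly when $B$ does not, and it contains a positive root $\gamma\neq\alpha_s$ exactly when $s\gamma\in B$.

\begin{lemma}\label{lem:twocovers}
Let $Y$, $Y\uplus\{\alpha\}$ and $Y\uplus\{\beta\}$ be sections of a line, with $\alpha\neq\beta$. Then $Y$ is empty and $\alpha,\beta$ are the ends of the line.
\end{lemma}

\begin{proof}
A nonempty section contains an end, and the sections containing a given end form a chain.
\end{proof}

\begin{lemma}\label{lem:symmetric}
Let $\prec$ be a total order on $\Phi^+$ and put $Z_\gamma=\{\beta\mid\beta\prec\gamma\}$. If $s_\gamma\cdot Z_\gamma=Z_\gamma\cup\{\gamma\}$ for all $\gamma$, then $\prec$ is a reflection order.
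\end{lemma}

\begin{proof}
Let $\beta\neq\gamma$ be positive roots. By hypothesis $\beta\in Z_\gamma^\pm$ if and only if $s_\gamma\beta\in Z_\gamma^\pm$. So if $s_\gamma\beta$ is positive, it lies on the same side of $\gamma$ as $\beta$. If it is negative, then $\gamma$ lies between $\beta$ and $-s_\gamma\beta$.

Applied to consecutive triples, the second statement shows that $\prec$ is monotone on a finite line and on each half of an infinite line. For an infinite line we may assume that $\beta_1\prec\beta_1'$. The first statement gives $\beta_1\prec s_{\beta_1}\beta_1'=\beta_2$ and $\beta_2'=s_{\beta_1'}\beta_1\prec\beta_1'$. Hence the $\beta_k$ increase and the $\beta_l'$ decrease. Finally $\beta_k\prec\beta_{2k+l-1}=s_{\beta_k}\beta_l'$, so $\beta_k\prec\beta_l'$.
\end{proof}

\section{Torsion Classes of a Preprojective Algebra}\label{sec:torsion}

Fix a field and a finite graph $G$ without loops, with vertex set $I$ and with $n_{ij}$ edges between $i$ and $j$. Its root system $\Phi_G\subset\mathbb R^I$ has simple roots $e_i$, with $(e_i,e_j)=-n_{ij}$ for $i\neq j$, and simple reflections $r_i$.

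Replace each edge by two opposite arrows $h,\bar h$, and choose signs $\varepsilon(h)=-\varepsilon(\bar h)$. Given finite dimensional spaces $M_i$ and maps $M_h\colon M_i\to M_j$ for the arrows $h\colon i\to j$, form
$$M_i\xrightarrow{\ u_i\ }\bigoplus_{h\colon i\to j}M_j\xrightarrow{\ v_i\ }M_i,\qquad u_i=(\varepsilon(h)M_h)_h,\quad v_i=(M_{\bar h})_h.$$
These data are a \emph{module} over the preprojective algebra of $G$ if $v_iu_i=0$ for all $i$. The \emph{dimension} of $M$ is $\sum_i(\dim M_i)e_i$, and $E_i$ denotes the module of dimension $e_i$. A \emph{brick} is a nonzero module whose nonzero endomorphisms are invertible.

A \emph{torsion class} is a nonempty class of modules closed under quotients and extensions. The torsion classes form a complete lattice $\mathbb T$ under inclusion, with least element $0$ and greatest element $1$. For $x\subset y$ in $\mathbb T$ put
$$x^\perp=\{M\mid \Hom(N,M)=0\text{ for all }N\in x\},\qquad \mathcal H(x,y)=x^\perp\cap y .$$
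The class $\mathcal H(x,y)$ grows with the interval $[x,y]$.

Let $J$ be a nonempty set of pairwise nonadjacent vertices. Let $a_J$ be the torsion class of modules supported on $J$; these are the direct sums of the $E_j$, $j\in J$. Let $c_J$ be the torsion class of modules with no quotient $E_j$, $j\in J$. Thus $M\in c_J$ when all $v_j$, $j\in J$, are surjective, and $M\in a_J^\perp$ when all $u_j$, $j\in J$, are injective.

We recall the reflection functors $\Sigma=\Sigma_J$ and $\Sigma^*=\Sigma_J^*$ of \cite{BK}. For each $j\in J$ they replace $(M_j,u_j,v_j)$ by
$$(\ker v_j,\ \text{inclusion},\ u_jv_j)\qquad\text{and}\qquad(\coker u_j,\ u_jv_j,\ \text{projection})$$
respectively. Neither changes $u_jv_j$, so the relations at the other vertices are preserved. The following properties come directly from the definitions and the snake lemma.

\begin{enumerate}
\item[(F1)] $\Sigma^*$ is right exact and $\Sigma$ is left exact. If $M\to N$ is surjective with kernel $K$, the cokernel of $\Sigma M\to\Sigma N$ lies in $a_J$, and it is zero if $K\in c_J$.
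\item[(F2)] $\Sigma^*M\in c_J$ and $\Sigma M\in a_J^\perp$. The module $\Sigma^*\Sigma M$ is the largest submodule of $M$ in $c_J$, and $\Sigma\Sigma^*M$ is the quotient of $M$ by its largest submodule in $a_J$. Consequently $\Sigma^*$ is left adjoint to $\Sigma$, and they restrict to inverse equivalences between $a_J^\perp$ and $c_J$. These equivalences act on dimensions by $r_J=\prod_{j\in J}r_j$.
\item[(F3)] The $v_j$ induce a map $\Sigma^*M\to M$ with kernel and cokernel in $a_J$. It is surjective if $M\in c_J$.
\end{enumerate}

\begin{lemma}\label{lem:reflect}
(a) The map $x\mapsto x^+=\{M\mid\Sigma^*M\in x\}$ is an order isomorphism from $[0,c_J]$ to $[a_J,1]$.

(b) If $x\subset y\subset c_J$, then $\Sigma$ restricts to an equivalence $\mathcal H(x,y)\to\mathcal H(x^+,y^+)$.

(c) Let $x\subset c_J$, $y=x\vee a_J$ and $z=y\cap c_J$. Then $z^+=y$ and $\mathcal H(z,y)=a_J$.
\end{lemma}

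\begin{proof}
(a) Since $\Sigma^*$ is right exact and kills $a_J$, the class $x^+$ is a torsion class containing $a_J$. For $y\supset a_J$ put $y^-=\{M\in c_J\mid\Sigma M\in y\}$. This is a torsion class by (F1). By (F2) we have $(x^+)^-=x$ and $(y^-)^+=\{M\mid \Sigma\Sigma^*M\in y\}=y$. Both maps preserve inclusion.

(b) We have $\mathcal H(x,y)\subset c_J$ and $\mathcal H(x^+,y^+)\subset a_J^\perp$. Let $M\in c_J$. Then $M\in y$ if and only if $\Sigma M\in y^+$. Since $\Sigma^*$ maps $x^+$ onto $x$, adjunction shows that $M\in x^\perp$ if and only if $\Sigma M\in(x^+)^\perp$.

(c) If $\Sigma^*M\in z$, then $M\in y$ by (F3). So $z^+\subset y$. If $M\in x$, then $\Sigma^*M\to M$ is surjective with kernel in $a_J$, so $\Sigma^*M\in y\cap c_J$. Hence $z^+$ contains both $x$ and $a_J$, and $z^+=y$. If $M\in\mathcal H(z,y)$, then $\Sigma^*M\in z$. So the map $\Sigma^*M\to M$ is zero and $M\in a_J$. The inclusion $a_J\subset\mathcal H(z,y)$ is clear.
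\end{proof}

We also write $r_J$ for the involution of $[0,c_J]\uplus[a_J,1]$ which exchanges $x$ and $x^+$. For $J=\{i\}$ the two intervals cover $\mathbb T$, since a torsion class either contains $E_i$ or lies in $c_i$. In general $r_J$ agrees on its domain with a composite of the $r_j$, $j\in J$. Indeed, $\Sigma_J^*$ is the composite of the $\Sigma_j^*$, and $\Sigma_j^*E_{j'}=E_{j'}$ for distinct $j,j'\in J$.

Let $F$ be the free product of groups of order two generated by symbols $r_i$, $i\in I$. It acts on both $\mathbb T$ and $\Phi_G$. For $f\in F$ and $i\in I$, put $\epsilon_{f,i}(x)=1$ if $E_i\in f^{-1}x$, and $\epsilon_{f,i}(x)=-1$ otherwise.

\begin{lemma}\label{lem:brick}
Let $x\subset y$ and suppose that $\epsilon_{f,i}(x)=-\epsilon$ and $\epsilon_{f,i}(y)=\epsilon$. Then $\mathcal H(x,y)$ contains a brick of dimension $\epsilon fe_i$.
\end{lemma}

\begin{proof}
We use induction on the length of $f$. If $f$ is the identity, then $\epsilon=1$ and $E_i$ is such a brick. Otherwise write $f=r_jg$ with $g$ shorter, so that $\epsilon_{f,i}=\epsilon_{g,i}\circ r_j$.

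Suppose first that $x$ and $y$ both lie in $[0,c_j]$ or both lie in $[a_j,1]$. Then $r_jx\subset r_jy$, and by induction $\mathcal H(r_jx,r_jy)$ contains a brick of dimension $\epsilon ge_i$. Lemma \ref{lem:reflect}(b) carries it to the required brick.

Otherwise $x\subset c_j$ and $a_j\subset y$. Put $z'=x\vee a_j$ and $z=r_jz'$. By Lemma \ref{lem:reflect}(c) we have $x\subset z\subset z'\subset y$. The sign $\epsilon_{f,i}$ passes from $-\epsilon$ to $\epsilon$ at one of these three steps, and the first and third steps have just been treated. If it happens at the second step, then $\epsilon_{g,i}(z)=\epsilon$ and $\epsilon_{g,i}(z')=-\epsilon$. By induction $\mathcal H(z,z')=a_j$ contains a brick of dimension $-\epsilon ge_i$. This brick is $E_j$. Hence $\epsilon fe_i=r_j(-e_j)=e_j$, and $E_j$ is the required brick.
\end{proof}

\begin{proposition}\label{prop:gamma}
One can attach to each $x\in\mathbb T$ a set $\Gamma(x)\subset\Phi_G^+$ with the following properties.

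(a) $e_i\in\Gamma(x)$ if and only if $E_i\in x$, and $\Gamma(r_ix)=r_i\cdot\Gamma(x)$.

(b) If $x\subset y$, then $\Gamma(x)\subset\Gamma(y)$, and each root of $\Gamma(y)\setminus\Gamma(x)$ is the dimension of a brick in $\mathcal H(x,y)$.

(c) $\Gamma(0)=\emptyset$ and $\Gamma(1)=\Phi_G^+$.
\end{proposition}

\begin{proof}
Each function $\epsilon_{f,i}$ takes both values, because $f$ permutes $\mathbb T$. We claim that it depends only on the root $fe_i$.

Suppose first that $fe_i=e_j$. If $x\subset c_j$, then $E_j\notin\mathcal H(0,x)$, and if $x\supset a_j$, then $E_j\notin\mathcal H(x,1)$. By Lemma \ref{lem:brick}, $\epsilon_{f,i}$ is constant on $[0,c_j]$ and on $[a_j,1]$. The two constants differ, and the lemma applied to $0\subset 1$ gives $\epsilon_{f,i}(1)=1$. Thus $\epsilon_{f,i}=\epsilon_{1,j}$. If now $fe_i=ge_j$, then
$$\epsilon_{f,i}(x)=\epsilon_{g^{-1}f,i}(g^{-1}x)=\epsilon_{1,j}(g^{-1}x)=\epsilon_{g,j}(x).$$

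We may therefore write $\epsilon_\beta$ for $\beta\in\Phi_G$. By definition $\epsilon_{f\beta}(fx)=\epsilon_\beta(x)$, and replacing $f$ by $fr_i$ shows that $\epsilon_{-\beta}=-\epsilon_\beta$. Put $\Gamma(x)=\{\beta\in\Phi_G^+\mid\epsilon_\beta(x)=1\}$. Then (a) is clear, and (b) follows from Lemma \ref{lem:brick} because dimensions are nonnegative. Part (c) follows from (b), since each $\epsilon_\beta$ takes both values.
\end{proof}

\section{Torsion Classes And Biclosed Sets In an Arbitrary Root System}\label{sec:biclosed}

We pass from graphs to the root system $\Phi$ by unfolding. Constructions of this kind are familiar from the theory of Artin groups; see \cite{Crisp} and \cite{HL}.

\begin{definition}
An \emph{unfolding} of $\Phi$ consists of a graph $G$ as above, a partition of $I$ into nonempty sets $I_s$, $s\in S$, of pairwise nonadjacent vertices, and real numbers $p_i>0$, such that
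$$\sum_{j\in I_t}n_{ij}p_j=-(\alpha_s,\alpha_t)\,p_i\qquad\text{for all } s\neq t\text{ and } i\in I_s .$$
\end{definition}

\begin{lemma}
The root system $\Phi$ has an unfolding.
\end{lemma}

\begin{proof}
For each pair $q=\{s,t\}$ there is a symmetric nonnegative integer matrix $N_q$, indexed by a finite set $Y_q$, with a positive eigenvector $p_q$ of eigenvalue $-(\alpha_s,\alpha_t)$. If $m=m_{st}$ is finite, take the adjacency matrix of the path on $1,\dots,m-1$ and $p_q(k)=\sin(k\pi/m)$. Otherwise take a $1\times1$ matrix. Let $I_s=\{s\}\times\prod_qY_q$ and $p_{(s,y)}=\prod_qp_q(y_q)$. For $q=\{s,t\}$, join $(s,y)$ to $(t,y')$ by $N_q(y_q,y_q')$ edges if $y$ and $y'$ agree outside the coordinate $q$, and by no edge otherwise.
\end{proof}

Fix an unfolding, and write $r_s,a_s,c_s$ for $r_J,a_J,c_J$ with $J=I_s$. Define $\pi\colon\mathbb R^I\to V$ by $\pi(e_i)=p_i\alpha_s$ for $i\in I_s$. The defining identity says that $\pi r_s=s\pi$. For $\gamma\in\Phi$ put
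$$\widehat\gamma=\{\beta\in\Phi_G\mid\pi(\beta)\in\mathbb R_{>0}\gamma\}.$$
Then $\widehat{\alpha_s}=\{e_i\mid i\in I_s\}$ and $\widehat{s\gamma}=r_s\widehat\gamma$. So the sets $\widehat\gamma$ are nonempty and disjoint, and $\widehat\gamma\subset\Phi_G^+$ for $\gamma\in\Phi^+$.

\begin{definition}
For $x\in\mathbb T$ put $\Theta(x)=\{\gamma\in\Phi^+\mid\widehat\gamma\subset\Gamma(x)\}$. Say that $x$ is \emph{uniform at} $\gamma\in\Phi^+$ if $\widehat\gamma$ is contained in or disjoint from $\Gamma(x)$. Say that $x$ is \emph{$d$-uniform} if it is uniform at every root of $X_d$. Let $\mathbb U$ be the set of torsion classes that are $d$-uniform for all $d$.
\end{definition}

The map $\Theta$ preserves inclusion. Proposition \ref{prop:gamma} and Lemma \ref{lem:reflect}(c) give the following two rules.

\begin{enumerate}
\item[(U1)] $x$ is uniform at $\alpha_s$ if and only if $x\in[0,c_s]\uplus[a_s,1]$. In that case $\Theta(r_sx)=s\cdot\Theta(x)$, and $r_sx$ is uniform at $\gamma\neq\alpha_s$ if and only if $x$ is uniform at $s\gamma$.
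\item[(U2)] If $x\subset c_s$ and $y=x\vee a_s$, then $x\subset r_sy\subset y$ and $\Gamma(y)=\Gamma(r_sy)\uplus\widehat{\alpha_s}$.
\end{enumerate}

In particular $\mathbb U$ is stable under each $r_s$. It contains $0$, $1$ and $a_s$, and $\Theta(a_s)=\{\alpha_s\}$.

\begin{lemma}\label{lem:join}
Let $x$ be the join of a nonempty family of $d$-uniform torsion classes $x_k$.

(a) $x$ is $d$-uniform.

(b) If $B$ is biclosed and $\Theta(x_k)\cap X_d\subset B$ for all $k$, then $\Theta(x)\cap X_d\subset B$.
\end{lemma}

\begin{proof}
We use induction on $d$, for all families and all $B$ at once. The case $d=1$ holds because $E_i\in x$ if and only if some $x_k$ contains $E_i$. Let $d>1$. It suffices to consider a root $\gamma$ of depth $d$. Choose a descent $s$ of $\gamma$.

Let $y_k$ be either $x_k$ or $x_k\vee a_s$. We observe that $r_sy_k$ is $(d-1)$-uniform. If $y_k=x_k$, this follows from (U1). Otherwise $x_k\subset c_s$, the class $y_k$ is $(d-1)$-uniform by induction, and (U2) applies. Also, if the $y_k$ all lie in $[0,c_s]$ or all lie in $[a_s,1]$, then Lemma \ref{lem:reflect}(a) gives
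\begin{equation}\label{eq:join}
r_sy=\bigvee_k r_sy_k,\qquad\text{where } y=\bigvee_k y_k .
\end{equation}

(a) Take $y_k=x_k$ for all $k$ if every $x_k$ lies in $c_s$, and take $y_k=x_k\vee a_s$ for all $k$ otherwise. Then $y=x$. By \eqref{eq:join} and induction, $r_sx$ is uniform at $s\gamma$. So $x$ is uniform at $\gamma$.

(b) This time take $y_k=x_k$ if $\alpha_s\notin B$, and $y_k=x_k\vee a_s$ if $\alpha_s\in B$. Then $\alpha_s\in\Theta(y_k)$ if and only if $\alpha_s\in B$, so \eqref{eq:join} holds. We claim that
$$\Theta(r_sy_k)\cap X_{d-1}\subset s\cdot B .$$
The root $\alpha_s$ lies in both sides or in neither. Let $\eta\neq\alpha_s$ lie in the left side. Then $s\eta\in\Theta(y_k)\cap X_d$, and we must show that $s\eta\in B$. If $y_k=x_k$, this is the hypothesis. Otherwise $\alpha_s\in B$, and induction applied to $x_k$ and $a_s$ gives $\Theta(y_k)\cap X_{d-1}\subset B$. This settles the case $s\eta\in X_{d-1}$. In the remaining case $s\eta$ is deeper than $\eta$, so it is a positive combination of $\eta$ and $\alpha_s$. By (U2) we have $\eta\in\Theta(y_k)$, hence $\eta\in B$. As $B$ is closed, $s\eta\in B$.

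By the claim and induction, applied to the biclosed set $s\cdot B$, we get $\Theta(r_sy)\cap X_{d-1}\subset s\cdot B$. If $\gamma\in\Theta(x)\subset\Theta(y)$, then $s\gamma\in\Theta(r_sy)\cap X_{d-1}$, and so $\gamma\in B$.
\end{proof}

\begin{lemma}\label{lem:wall}
Let $x\subset y$ in $\mathbb U$ and $\gamma\in\Theta(y)\setminus\Theta(x)$. There are $z,z'\in\mathbb U$ such that $x\subset z\subset z'\subset y$ and
$$\Theta(z')=\Theta(z)\uplus\{\gamma\}=s_\gamma\cdot\Theta(z).$$
\end{lemma}

\begin{proof}
If $\gamma=\alpha_s$, take $z'=x\vee a_s$ and $z=r_sz'$. They lie in $\mathbb U$ by Lemma \ref{lem:join}(a), and they have the required properties by (U1) and (U2).

Otherwise let $s$ be a descent of $\gamma$. If $\alpha_s\in\Theta(y)\setminus\Theta(x)$, insert the pair just constructed for $\alpha_s$ between $x$ and $y$. The root $\gamma$ is then acquired at the first or the third step, and we replace $x\subset y$ by that step. So we may assume that $x,y$ both lie in $[0,c_s]$ or both lie in $[a_s,1]$. By induction on depth there is a pair for $s\gamma$ between $r_sx$ and $r_sy$. Its image under $r_s$ is a pair for $\gamma$ between $x$ and $y$.
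\end{proof}

\begin{lemma}\label{lem:order}
The images under $\Theta$ of a finite chain in $\mathbb U$ are initial sections of one reflection order. In particular they are biclosed.
\end{lemma}

\begin{proof}
Add $0$ and $1$ to the chain, and enumerate the countable set $\Phi^+$. For each root $\gamma$ in turn, insert the pair of Lemma \ref{lem:wall} at the step of the current finite chain where $\gamma$ is acquired. Apply $\Theta$ to the union of these chains. We obtain a chain of sets which, for every $\gamma$, has two members $Z_\gamma$ and $Z_\gamma\uplus\{\gamma\}=s_\gamma\cdot Z_\gamma$. Declare $\beta\prec\gamma$ if $\beta\in Z_\gamma$. This is a total order, and every member of the chain is an initial section of it. It is a reflection order by Lemma \ref{lem:symmetric}.
\end{proof}

\begin{lemma}\label{lem:onto}
For a biclosed set $B$, put $x_B=\bigvee\{x\in\mathbb U\mid\Theta(x)\subset B\}$. Then $x_B\in\mathbb U$ and $\Theta(x_B)=B$.
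\end{lemma}

\begin{proof}
By Lemma \ref{lem:join}, $x_B\in\mathbb U$ and $\Theta(x_B)\subset B$. We show that $\gamma\in B$ implies $\gamma\in\Theta(x_B)$, by induction on the depth of $\gamma$ and for all $B$ at once. If $\gamma=\alpha_s$, then $a_s\subset x_B$ and we are done. Otherwise let $s$ be a descent of $\gamma$ and put $y=x_{s\cdot B}$. The sets $\Theta(y)\subset s\cdot B$ contain the same simple roots, so $\Theta(r_sy)=s\cdot\Theta(y)\subset B$. Hence $r_sy\subset x_B$. By induction $s\gamma\in\Theta(y)$, so $\gamma\in\Theta(r_sy)\subset\Theta(x_B)$.
\end{proof}

\begin{theorem}\label{thm:structure}
(1) The poset $\mathscr B(\Phi^+)$ has all joins. If $B$ and the $B_k$ are biclosed and $B_k\cap X_d\subset B$ for all $k$, then $(\bigvee_kB_k)\cap X_d\subset B$.

(2) If $A\subset B$ are biclosed and $\gamma\in B\setminus A$, there is a biclosed set $Z$ with $A\subset Z\subset B\setminus\{\gamma\}$ and $s_\gamma\cdot Z=Z\cup\{\gamma\}$.

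(3) The members of a finite chain of biclosed sets are initial sections of one reflection order.
\end{theorem}

\begin{proof}
The set $\Theta(\bigvee_kx_{B_k})$ contains every $B_k$, and it is biclosed by Lemmas \ref{lem:join}(a) and \ref{lem:order}. Lemma \ref{lem:join}(b) shows that it is the join of the $B_k$ and that it has the property in (1). Since $B\mapsto x_B$ preserves inclusion, (2) and (3) follow from Lemmas \ref{lem:wall} and \ref{lem:order}.
\end{proof}

When $\Phi$ is itself the root system of a graph, the construction has a simple description.

\begin{theorem}\label{thm:quotient}
For every graph $G$, the set $\Gamma(x)$ consists of the roots of $\Phi_G^+$ that are dimensions of bricks in $x$. The map $\Gamma\colon\mathbb T\to\mathscr B(\Phi_G^+)$ is surjective and preserves all joins and meets.
\end{theorem}

\begin{proof}
The graph $G$ is an unfolding of $\Phi_G$ with $\mathbb U=\mathbb T$ and $\Theta=\Gamma$. So $\Gamma$ maps onto $\mathscr B(\Phi_G^+)$ and preserves joins, by Lemmas \ref{lem:join}, \ref{lem:order} and \ref{lem:onto}. By Proposition \ref{prop:gamma}, each root in $\Gamma(x)$ is the dimension of a brick in $x$, and each other positive root is the dimension of a brick in $x^\perp$.

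Conversely, let $M$ be a brick of dimension $\gamma\in\Phi_G^+$. We show by induction on depth that $M\in x$ implies $\gamma\in\Gamma(x)$, and that $M\in x^\perp$ implies $\gamma\notin\Gamma(x)$. This is clear if $\gamma$ is simple. Otherwise let $r_i$ be a descent of $\gamma$. No nonzero endomorphism of $M$ factors through $E_i$, so $M$ lies in $c_i$ or in $a_i^\perp$.

Suppose that $M\in x$. If $M\in c_i$, replace $x$ by $x\cap c_i$ and regard $M$ as an object of $\mathcal H(0,x)$. If not, then $a_i\subset x$ and $M\in\mathcal H(a_i,x)$. In both cases Lemma \ref{lem:reflect}(b) gives a brick of dimension $r_i\gamma$ in $r_ix$, and induction applies. Suppose that $M\in x^\perp$. If $M\in a_i^\perp$, replace $x$ by $x\vee a_i$ and use $\mathcal H(x,1)$. If not, then $x\subset c_i$ and we use $\mathcal H(x,c_i)$. Now we get a brick of dimension $r_i\gamma$ in $(r_ix)^\perp$, and induction applies again.

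Finally, sending $x$ to the class of vector space duals of the modules in $x^\perp$ is an order reversing bijection of $\mathbb T$. By the above it replaces $\Gamma(x)$ by its complement. Hence $\Gamma$ also preserves meets.
\end{proof}

\section{Finite Lattices of Biclosed Sets And Their Faces}\label{sec:finite}

For $\Delta\subset\Phi^+$, let $W_\Delta$ be the subgroup generated by the reflections in the roots of $\Delta$, and let $\Psi_\Delta$ be its set of positive roots.

\begin{lemma}\label{lem:face}
Let $Z$ be biclosed, and let $\Delta$ be a set of positive roots with $s_\alpha\cdot Z=Z\uplus\{\alpha\}$ for all $\alpha\in\Delta$. Then any two roots of $\Delta$ are the ends of a line, and $\Delta$ is the canonical simple system of $W_\Delta$. Moreover $Z\cap\Psi_\Delta=\emptyset$ and $Z\cup\Psi_\Delta$ is biclosed.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:twocovers}, and it implies the second. Put $\Psi=\Psi_\Delta$. For $w\in W_\Delta$ and $\alpha\in\Delta$, the set $ws_\alpha Z^\pm$ is obtained from $wZ^\pm$ by replacing $-w\alpha$ with $w\alpha$. By induction on length in $W_\Delta$ we get
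\begin{equation}\label{eq:orbit}
w\cdot Z=Z\uplus(\Phi_w\cap\Psi)\qquad\text{for all }w\in W_\Delta .
\end{equation}
Since $\gamma\in\Phi_{s_\gamma}$ for each $\gamma\in\Psi$, it follows that $Z\cap\Psi=\emptyset$.

We check that $Z\cup\Psi$ meets each line $L$ in a section. This is clear if $L\cap\Psi=\emptyset$. If $L\cap\Psi=\{\gamma\}$, the intersection is $L\cap(s_\gamma\cdot Z)$. Otherwise $L\cap\Psi$ is the positive system of a dihedral reflection subgroup. Let $\gamma_1,\gamma_2$ be its canonical simple roots, so that $\Phi_{s_{\gamma_k}}\cap L\cap\Psi=\{\gamma_k\}$. By \eqref{eq:orbit}, both sets $(Z\cap L)\uplus\{\gamma_k\}$ are sections of $L$. By Lemma \ref{lem:twocovers}, $\gamma_1$ and $\gamma_2$ are the ends of $L$. Hence $L\subset\Psi$.
\end{proof}

Fix biclosed sets $A\subset B$ and an integer $d\geq1$. Put $X=X_d$ and
$$\mathscr L=\{C\cap X\mid C\text{ biclosed},\ A\subset C\subset B\}.$$
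By Theorem \ref{thm:structure}(1), $\mathscr L$ is a finite lattice under inclusion. For $P\in\mathscr L$, let $P^\uparrow$ be the join of all biclosed sets $C$ with $A\subset C\subset B$ and $C\cap X\subset P$. The same theorem gives $P^\uparrow\cap X=P$, so $P^\uparrow$ is the largest such $C$. The map $P\mapsto P^\uparrow$ preserves inclusion. Put
$$\Delta(P)=\{\alpha\in X\setminus P\mid P\cup\{\alpha\}\in\mathscr L\}.$$

\begin{proposition}\label{prop:faces}
(1) Every element covering $P$ in $\mathscr L$ has the form $P\uplus\{\alpha\}$, and then $s_\alpha\cdot P^\uparrow=P^\uparrow\uplus\{\alpha\}$.

(2) Let $\Delta\subset\Delta(P)$. Then $P^\uparrow\uplus\Psi_\Delta$ is a biclosed subset of $B$. The least element of $\mathscr L$ containing $P\cup\Delta$ is $P_\Delta=P\uplus(\Psi_\Delta\cap X)$, and $P_\Delta\cap\Delta(P)=\Delta$.

(3) If $|\Delta|=2$, then $\Psi_\Delta$ is a line and $[P,P_\Delta]$ has exactly two maximal chains. They add the roots of $\Psi_\Delta\cap X$ in the angular order and in its reverse.
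\end{proposition}

\begin{proof}
(1) Let $Q$ cover $P$ and let $\alpha\in Q\setminus P$. Apply Theorem \ref{thm:structure}(2) to $P^\uparrow\subset Q^\uparrow$ and $\alpha$, obtaining $Z$. The intersections of $Z$ and $Z\cup\{\alpha\}$ with $X$ are distinct elements of $[P,Q]$, so they are $P$ and $Q$. The maximality of $P^\uparrow$ gives $Z=P^\uparrow$.

(2) By (1), Lemma \ref{lem:face} applies to $P^\uparrow$ and $\Delta$. Every closed set containing $\Delta$ contains $\Psi_\Delta$. This shows that $\Psi_\Delta\subset B$ and that $P_\Delta$ is the least element containing $P\cup\Delta$. The lemma also applies to $\Delta(P)$. So $W_\Delta$ is a standard parabolic subgroup of $W_{\Delta(P)}$, and $\Psi_\Delta\cap\Delta(P)=\Delta$.

(3) By Lemma \ref{lem:face}, $\Delta$ is the set of ends of a line, which is $\Psi_\Delta$. A maximal chain adds one root at a time, and each of its members meets $\Psi_\Delta\cap X$ in an initial or final section. So the chain is determined by the end which it adds first, and both ends occur.
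\end{proof}

\begin{definition}
For nonempty $\Delta\subset\Delta(P)$, the interval $[P,P_\Delta]$ is a \emph{face} of $\mathscr L$ of \emph{rank} $|\Delta|$. The two maximal chains of a face of rank two are its \emph{sides}.
\end{definition}

\begin{example*}
The rank of a face can exceed the rank of $W$. Let $\Phi=\Phi_G$, where $G$ is the complete bipartite graph on $\{1,2,3\}$ and $\{4,5,6\}$. Take $A=\emptyset$, $B=\Phi^+$, $d=2$ and $P=\{e_1,e_2,e_3\}$. For $i\leq3<j$, consider the torsion class generated by $E_1,E_2,E_3$ and the brick with submodule $E_j$ and quotient $E_i$ of dimension $e_i+e_j$. By Theorem \ref{thm:quotient} it gives the element $P\cup\{e_i+e_j\}$ of $\mathscr L$. So there is a face of rank nine, and every subset of these nine linearly dependent roots is cut out by a biclosed set. In particular $\mathscr L$ is not the poset of regions of the hyperplanes orthogonal to $X$.
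\end{example*}

\section{Connectivity of the Braid Graph}\label{sec:braid}

Let $(W,S)$ be a Coxeter system of any rank and let $R\subset\Phi^+$ be finite. The vertices of the \emph{braid graph} of $R$ are the total orders on $R$ induced by reflection orders. Two vertices are adjacent if, for some line $L$, the roots of $R\cap L$ are consecutive in one of them and reversing these roots produces the other. The following is \cite[Conjecture 6.1]{Wang}.

\begin{conjecture}[Dyer]\label{conj:dyer}
For every Coxeter system and every finite $R\subset\Phi^+$, the braid graph of $R$ is connected.
\end{conjecture}

Suppose that a line $L$ is an interval of a reflection order, so that no other root lies between two roots of $L$. Reversing $L$ gives another reflection order, because any other line meets $L$ at most once. We call this operation a \emph{braid move}.

Let $A\subset B$ be biclosed. Call a reflection order \emph{adapted} if $A$ and $B$ are initial sections of it. For finite $R\subset B\setminus A$, let $\mathscr G(R;A,B)$ be the graph whose vertices are the restrictions to $R$ of the adapted reflection orders. Two distinct vertices are adjacent if they are the restrictions of two adapted orders that differ by a braid move. The graph $\mathscr G(R;\emptyset,\Phi^+)$ is a subgraph of the braid graph of $R$ with the same vertices.

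In the next two lemmas $S$ is finite and $\mathscr L$ is as in section \ref{sec:finite}. For $P\subset Q$ in $\mathscr L$, let $\mathscr C(P,Q)$ be the graph whose vertices are the maximal chains of $[P,Q]$. Its edges are the \emph{flips}, which replace one side of a face of rank two by the other side.

\begin{lemma}\label{lem:flips}
The graph $\mathscr C(P,Q)$ is connected.
\end{lemma}

\begin{proof}
This is the usual argument for polygonal lattices; compare \cite{Reading}. We use induction on $|Q\setminus P|$. Chains with the same first step are connected by induction. Let $\alpha,\beta$ be distinct roots of $\Delta(P)\cap Q$. Then $P_{\{\alpha,\beta\}}\subset Q$. Continue both sides of the face $[P,P_{\{\alpha,\beta\}}]$ by the same maximal chain up to $Q$. This gives an edge from a chain beginning with $\alpha$ to a chain beginning with $\beta$.
\end{proof}

By Proposition \ref{prop:faces}(1), a maximal chain of $\mathscr L$ can be viewed as a total order on $X\cap(B\setminus A)$.

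\begin{lemma}\label{lem:lift}
The maximal chains of $\mathscr L$ are exactly the restrictions to $X\cap(B\setminus A)$ of the adapted reflection orders. Two chains that differ by a flip are the restrictions of two adapted orders that differ by a braid move.
\end{lemma}

\begin{proof}
The initial sections of an adapted order that lie between $A$ and $B$ give a chain in $\mathscr L$ which adds one root at a time. Conversely, given a maximal chain $P_0\subset\dots\subset P_n$, apply Theorem \ref{thm:structure}(3) to
$$A\subset P_0^\uparrow\subset\dots\subset P_n^\uparrow=B.$$

Now suppose that $P_i\subset\dots\subset P_j$ is a side of a face of rank two, with line $L$. By Proposition \ref{prop:faces}(2), $P_i^\uparrow\uplus L$ is biclosed and contained in $P_j^\uparrow$. Apply Theorem \ref{thm:structure}(3) to
$$A\subset P_0^\uparrow\subset\dots\subset P_i^\uparrow\subset P_i^\uparrow\uplus L\subset P_j^\uparrow\subset\dots\subset P_n^\uparrow .$$
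We obtain an adapted order in which $L$ is an interval. This order and the one obtained by reversing $L$ restrict to the two chains of the flip.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(W,S)$ be any Coxeter system, let $A\subset B$ be biclosed, and let $R\subset B\setminus A$ be finite. Then $\mathscr G(R;A,B)$ is nonempty and connected. In particular Conjecture \ref{conj:dyer} is true.
\end{theorem}

\begin{proof}
Suppose first that $S$ is finite, and choose $d$ with $R\subset X_d$. By Lemma \ref{lem:lift}, restriction to $R$ maps the maximal chains of $\mathscr L$ onto the vertices of $\mathscr G(R;A,B)$, and it sends a flip to an edge or to a single vertex. So the theorem follows from Lemma \ref{lem:flips}.

Now let $S$ be arbitrary. Consider the finite sets $K\subset S$ for which $R$ lies in the standard parabolic subsystem $\Phi_K$. For each of them let $\mathscr G_K$ be the graph formed in $\Phi_K$ from $R$, $A\cap\Phi_K$ and $B\cap\Phi_K$. It is nonempty and connected. A line through two roots of $R$ lies in $\Phi_K$, so restricting reflection orders shows that $\mathscr G_{K'}\subset\mathscr G_K$ for $K\subset K'$, and that $\mathscr G(R;A,B)\subset\mathscr G_K$. These graphs are finite, so $\mathscr G_K$ equals a fixed graph $\mathscr G$ for all large $K$.

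It remains to show that $\mathscr G\subset\mathscr G(R;A,B)$. The total orders on $\Phi^+$ form a compact subspace of $\{0,1\}^{\Phi^+\times\Phi^+}$. Fix a vertex of $\mathscr G$. For each $K$, consider the orders which induce this vertex on $R$ and an adapted reflection order on $\Phi_K^+$. They form a nonempty closed set, which shrinks as $K$ grows. An order in the intersection of these sets is an adapted reflection order on $\Phi^+$. An edge of $\mathscr G$ determines the line being reversed, and the same argument applies to the pairs of orders which realize this edge by a braid move on $\Phi_K^+$.
\end{proof}

For $A=\emptyset$ and $B=R=\Phi_w$, the theorem says that the reduced expressions of $w$ are connected by braid moves. As in that case, it reduces identities between ordered products to rank two.

\begin{corollary}
Let $g_\gamma$, $\gamma\in\Phi^+$, be elements of a monoid, all but finitely many equal to the identity. Suppose that on each line the products of the $g_\gamma$ in the angular order and in its reverse agree. Then for biclosed $A\subset B$, the ordered product of the $g_\gamma$ over $B\setminus A$ is the same for all adapted reflection orders.
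\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to $R=\{\gamma\in B\setminus A\mid g_\gamma\neq1\}$. The line reversed along an edge lies in $B\setminus A$, since both orders are adapted. So the product is constant along edges.
\end{proof}

\begin{remark*}
The positive system cannot be replaced by an arbitrary closed set $\Lambda$ with $\Phi=\Lambda\uplus-\Lambda$, because adapted orders may then fail to exist. Let $\Phi$ be of type $\widetilde A_3$, with simple roots $\alpha_1,\dots,\alpha_4$ in cyclic order. Project it to type $A_3$ by $\alpha_i\mapsto t_i-t_{i+1}$, with indices modulo $4$. Let $B_1$ (resp.\ $B_2$) consist of the positive roots whose image $t_i-t_j$ has $i$ odd (resp.\ $j$ odd). Both sets are biclosed, so $B_1^\pm$ and $B_2^\pm$ are closed. Put $\Lambda=B_1^\pm$ and $C=\Lambda\cap-B_2^\pm$. Then $C$ and $\Lambda\setminus C$ are closed, and
$$\alpha_1,\,-\alpha_2,\,\alpha_3,\,-\alpha_4\in C,\qquad
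\alpha_1+\alpha_2,\,-\alpha_2-\alpha_3,\,\alpha_3+\alpha_4,\,-\alpha_4-\alpha_1\in\Lambda\setminus C.$$
Suppose that $C$ is an initial section of a total order on $\Lambda$ in which sums lie between their summands. From $\alpha_1=(-\alpha_2)+(\alpha_1+\alpha_2)$ and three similar identities we get $\alpha_1\prec-\alpha_4\prec\alpha_3\prec-\alpha_2\prec\alpha_1$, which is absurd. This also disproves the conjecture on maximal chains in Section 2.7 of the arXiv version of \cite{DyerWeak}.
\end{remark*}

\section{Relations Among Braid Moves And a Homotopy Sphere}\label{sec:higher}

Let $S$ be finite and keep the notation $\mathscr L$ and $\mathscr C(P,Q)$. By Lemma \ref{lem:lift}, the maximal chains and flips of $\mathscr L$ are induced by adapted reflection orders and braid moves.

There are two evident kinds of closed walks in $\mathscr C(P,Q)$. Suppose that a chain contains sides of two faces $[P_1,Q_1]$ and $[P_2,Q_2]$ of rank two, with $Q_1\subset P_2$. The two flips commute and give a \emph{square}. A \emph{loop of rank three} is a closed walk whose chains all pass through the bottom and the top of one face of rank three and agree outside that face. For reduced expressions of group elements, the next theorem is due to Tits; see \cite[Chapter 2]{Ronan}.

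\begin{theorem}\label{thm:relations}
The complex obtained from $\mathscr C(P,Q)$ by attaching a disc along every square and every loop of rank three is simply connected.
\end{theorem}

\begin{proof}
We use induction on $|Q\setminus P|$, the case $P=Q$ being trivial. Put $\Delta=\Delta(P)\cap Q$. For $\alpha\in\Delta$, the chains beginning with $\alpha$ carry a copy of the complex of $[P\cup\{\alpha\},Q]$. These copies are disjoint, and they are simply connected by induction. Collapse each of them to a point, labelled by $\alpha$. This does not change the fundamental group.

An edge from $\alpha$ to $\beta$ is a flip of the face $[P,P_{\{\alpha,\beta\}}]$. So these edges are indexed by the vertices of $\mathscr C(P_{\{\alpha,\beta\}},Q)$. Two edges with adjacent indices are opposite sides of a square whose other sides have been collapsed. By Lemma \ref{lem:flips}, all edges from $\alpha$ to $\beta$ are therefore homotopic. Hence the fundamental group is normally generated by the triangles of the complete graph on $\Delta$.

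Let $\Delta'\subset\Delta$ have three elements, and fix a maximal chain from $P_{\Delta'}$ to $Q$. The chains ending with it form a copy of $\mathscr C(P,P_{\Delta'})$. In this copy, the chains with a given first step form a connected subgraph, and any two of these three subgraphs are joined by an edge. So the triangle on $\Delta'$ is the image of a loop of rank three.
\end{proof}

A vertex of $\mathscr C(P,Q)$ is a succession of faces of rank one, and an edge is a succession of faces in which one has rank two and the others have rank one. We now allow all ranks.

\begin{definition}
A \emph{subdivision} of $[P,Q]$ is a chain $P=P_0\subsetneq\dots\subsetneq P_k=Q$ with $k\geq2$, such that each $[P_{i-1},P_i]$ is a face. The subdivisions form a poset $\mathscr S(P,Q)$ under inclusion of chains.
\end{definition}

If $W$ is finite and $\mathscr L$ is its weak order, the subdivisions of $\mathscr L$ are the proper cellular strings of the permutohedron. In that case the sphere below was found by Billera, Kapranov and Sturmfels \cite{BKS}; see also Bj\"orner \cite{Bjorner}. The homotopy type of a poset is that of its order complex, and the empty poset is a sphere of dimension $-1$.

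\begin{theorem}\label{thm:sphere}
Let $P\subsetneq Q$ in $\mathscr L$. If $[P,Q]$ is a face of rank $r$, then $\mathscr S(P,Q)$ is homotopy equivalent to a sphere of dimension $r-2$. Otherwise it is contractible. In particular, for $A=\emptyset$, $B=\Phi^+$ and every $d\geq1$, the poset $\mathscr S(\emptyset,X_d)$ is homotopy equivalent to a sphere of dimension $|S|-2$.
\end{theorem}

\begin{proof}
We first prove the dichotomy for the open interval $(P,Q)$. Put $\Delta=\Delta(P)\cap Q$. By Proposition \ref{prop:faces}, the map $Y\mapsto P_{\Delta\cap Y}$ is an order preserving retraction of $(P,Q)$, with $P_{\Delta\cap Y}\subset Y$. So $(P,Q)$ is homotopy equivalent to its image. The image is isomorphic to the poset of nonempty subsets of $\Delta$, with $\Delta$ itself omitted exactly when $[P,Q]$ is a face. It is thus a sphere of dimension $|\Delta|-2$ in that case, and contractible otherwise.

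We now follow Bj\"orner's method of essential chains \cite{Bjorner}. The poset of all chains $P=P_0\subsetneq\dots\subsetneq P_k=Q$ with $k\geq2$ is the barycentric subdivision of $(P,Q)$. Delete from it the chains that are not subdivisions, one at a time and in order of increasing length. When a chain is deleted, all chains properly containing it are still present. They form the face poset of the topological join of the open intervals $(P_{i-1},P_i)$, and one of these intervals is contractible. So the link of the deleted element is contractible, and the homotopy type does not change. Hence $\mathscr S(P,Q)$ is homotopy equivalent to $(P,Q)$.

Finally, let $A=\emptyset$ and $B=\Phi^+$. Then $X_1\subset\Delta(\emptyset)$ and $\Psi_{X_1}=\Phi^+$. So $[\emptyset,X_d]$ is a face of rank $|S|$.
\end{proof}

\end{document}
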